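\documentclass[12pt, reqno]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\hM}{\widehat M}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\dive}{div}

\numberwithin{equation}{section}

\begin{document}

\title{Tori are conformally isoperimetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conformal class on the $n$-torus, or on any
enlargeable manifold, contains a (possibly singular) metric whose
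universal cover satisfies the Euclidean isoperimetric inequality,
with the sharp constant.  This replaces the uniformization theorem in
C.~Loewner's argument.  We deduce that H.~Minkowski's bound for the
systolic ratio of flat tori holds for all Riemannian metrics, up to a
factor $1+O(1/n)$ in the volume.  The isoperimetric metric comes from
a Brunn--Minkowski inequality on manifolds, and the systolic bound
from the symmetry of its Green functions.
\end{abstract}

\maketitle

\tableofcontents

\section{Hermite constant and isoperimetric metrics}

Let $(M,g)$ be a closed connected Riemannian $n$-manifold which is not
simply connected.  Its systole, $\sys(g)$, is the length of a shortest
noncontractible loop.  For {\em flat\/} metrics on the torus $\T^n$,
the best constant in the inequality
\begin{equation}
\label{hermite}
\sys(g)^2\leq\gamma_n\vol(g)^{2/n}
\end{equation}
is the Hermite constant $\gamma_n$.  A ball of radius
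$\frac12\sys(g)$ embeds in a flat torus, which gives Minkowski's
inequality
\begin{equation}
\label{mink}
\omega_n\left(\tfrac12\sys(g)\right)^n\leq\vol(g),
\end{equation}
where $\omega_n$ is the volume of the unit ball of $\R^n$.

Loewner showed that \eqref{hermite} holds for all metrics on $\T^2$,
see \cite{Pu}.  His proof starts from the uniformization theorem, and
then averages over loops of the flat metric in the conformal class.
M.~Katz and S.~Sabourau extended the inequality to hyperelliptic
surfaces \cite{KS1} and to genus at least $20$ \cite{KS2}, see also
\cite{LS}.  The remaining genera were settled by Q.~Li \cite{Li},
using a theorem of O.~Chodosh and N.~Vikman \cite{CV} on areas of
balls.  Conformal representation is at the root of all these results.

For $n\geq 3$, most conformal classes on $\T^n$ contain no flat
metric.  We will see that one global property of flat metrics can
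nevertheless be achieved in every class.

\begin{definition}
A metric on a closed $n$-manifold is called {\em isoperimetric\/} if
every bounded smooth domain $\Omega$ of the universal cover satisfies
\begin{equation}
\label{iso}
\area(\partial\Omega)\geq n\,\omega_n^{1/n}\vol(\Omega)^{(n-1)/n}.
\end{equation}
\end{definition}

Small balls show that the constant in \eqref{iso} cannot be increased,
and that a smooth isoperimetric metric has nonpositive scalar
curvature.  Integrating \eqref{iso} over concentric balls, one also
finds that such a metric satisfies~\eqref{mink}.

\begin{question}
\label{q}
Does every conformal class on $\T^n$ contain an isoperimetric metric?
Does every metric on $\T^n$ satisfy Minkowski's inequality?
\end{question}

The second half of the question would follow from M.~Gromov's
generalized Geroch conjecture, recalled in Section~\ref{two}.  We
answer the first half, allowing singular conformal factors as is
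customary in conformal systolic problems \cite{Ba}.  We answer the
second half up to a factor which tends to~$1$.  See
Theorems~\ref{main} and~\ref{systole} for the precise and more general
statements.

\begin{theorem}
Every conformal class on $\T^n$ contains a possibly singular
isoperimetric metric.
\end{theorem}

\begin{theorem}
\label{intro2}
Every Riemannian metric $g$ on $\T^n$, $n\geq 3$, satisfies
\[
\omega_n\left(\tfrac12\sys(g)\right)^n\leq\kappa_n\vol(g),
\]
where $\kappa_3=\frac73$ and $\kappa_n\leq\frac{n+1}{n-1}$ for
$n\geq4$.  In particular, $\sys(g)$ is at most twice the largest
systole of a flat $n$-torus of the same volume.
\end{theorem}

Section~\ref{two} reviews earlier estimates.  In Section~\ref{three}
we state the results for enlargeable manifolds and derive two
corollaries.  The main tool is established in Section~\ref{four}.  We
use it in Section~\ref{five} to construct the isoperimetric metric,
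and prove the systolic inequality in Section~\ref{six}.

\section{Earlier estimates}
\label{two}

The {\em systolic ratio\/} of a metric $g$ is
$\SR(g)=\sys(g)^n/\vol(g)$.  By the Minkowski--Hlawka theorem
\cite{Hl} and by \eqref{mink}, its maximum over flat tori satisfies
\begin{equation}
\label{mh}
\frac{2\zeta(n)}{\omega_n}\leq\gamma_n^{n/2}\leq\frac{2^n}{\omega_n}.
\end{equation}
Thus $\gamma_n$ is of order $n$.

Gromov \cite{Gr1} proved that the systolic ratio of an essential
$n$-manifold is bounded in terms of $n$.  L.~Guth \cite{Gu1} adapted
the minimal hypersurface descent of R.~Schoen and S.-T.~Yau \cite{SY}
to obtain $\SR(g)\leq(8n)^n$ on tori.  Refining an argument of
P.~Papasoglu \cite{Pa}, A.~Nabutovsky \cite{Na} showed that
\begin{equation}
\label{nab}
\SR(g)\leq 2^{n-1}\,n!
\end{equation}
on all essential manifolds.  This gives a constant of order $n^2$ in
place of~$\gamma_n$ in \eqref{hermite}.  For $\T^3$, the bound
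\eqref{nab} is $24$, Theorem~\ref{intro2} gives $14/\pi<4.46$, and
the best flat metric has ratio $\sqrt2$.

\begin{remark}
Inequality \eqref{hermite} does hold for all metrics on $\T^n$ if the
systole is replaced by the stable systole, see \cite{Gr3,BI}.  The
latter can be much smaller than the systole when $n\geq3$.
\end{remark}

Let $v(R)$ be the largest volume of a ball of radius $R$ in the
universal cover.  The generalized Geroch conjecture \cite{Gr2,Gu2}
predicts that every metric on $\T^n$ satisfies
\begin{equation}
\label{geroch}
v(R)\geq\omega_nR^n\qquad\text{for all } R>0.
\end{equation}
In the limit $R\to0$, this says that the torus has no metric of
positive scalar curvature \cite{SY,GL}.  In the limit $R\to\infty$, it
is a theorem of D.~Burago and S.~Ivanov \cite{BI}.  It is known up to
a dimensional constant~\cite{Gu3}, and was proved for $n=2$ in
\cite{CV}.  Taking $R=\frac12\sys(g)$ in \eqref{geroch} gives
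\eqref{mink}.

\section{Large coverings and isoperimetric weights}
\label{three}

From now on $n\geq2$ and $p=\frac n{n-1}$.  Unless a measure is
displayed, integrals are taken with respect to the Riemannian volume
of $g$.  Let $\hM\to M$ be a connected normal covering, with deck group
$\Gamma$.  Functions and measures on $M$ are identified with their
lifts to $\hM$.

\begin{definition}
\label{large}
The covering $\hM$ is {\em large\/} if, for every $\varepsilon>0$,
there is an oriented intermediate covering $M'=\hM/\Gamma'$, with
$\Gamma'\subset\Gamma$, and a smooth $\varepsilon$-Lipschitz map
$M'\to S^n$ of nonzero degree which is constant outside a compact set.
The manifold $M$ is {\em enlargeable\/} if its universal cover is
large.
\end{definition}

This is the notion of Gromov and H.~B.~Lawson \cite{GL}, with no spin
condition.  It does not depend on the metric.  Tori and closed
manifolds of nonpositive curvature are enlargeable, as is every
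manifold which maps to one of them with nonzero degree.  If
$M\to\T^n$ has nonzero degree, then the covering defined by the kernel
of $\pi_1(M)\to\Z^n$ is already large.

A {\em weight\/} is a nonnegative function $\nu\in L^p(M)$ which is
not zero almost everywhere.  It defines a singular conformal metric
$\nu^{2/(n-1)}g$, with volume density $\nu^p$ and hypersurface density
$\nu$.  For such a metric we understand \eqref{iso} in its usual
functional form, which is \eqref{sob} below.

\begin{theorem}
\label{main}
Let $\hM$ be a large covering of a closed Riemannian manifold $(M,g)$.
Then there is a weight $\nu$ on $M$ such that
\begin{equation}
\label{sob}
\int_{\hM}|\nabla f|\,\nu\;\geq\;
n\,\omega_n^{1/n}\left(\int_{\hM}|f|^p\,\nu^p\right)^{1/p}
\end{equation}
for every compactly supported Lipschitz function $f$ on $\hM$.  If the
right-hand side is multiplied by any $\theta<1$, then $\nu$ can be
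chosen smooth.
\end{theorem}

Denote by $\sys(g,\hM)$ the least length of a loop in $M$ whose lifts
to $\hM$ are not closed.  It is at least $\sys(g)$.  For $n\geq3$, set
\begin{equation}
\label{kappa}
\kappa_n=\int_0^1\left(1+s^{n-2}\right)^{\frac{n-1}{n-2}}ds .
\end{equation}
We have $\kappa_3=\frac73$.  For $n\geq4$ and $0\leq x\leq1$,
convexity gives
$(1+x)^{\frac{n-1}{n-2}}\leq(1+x)^{3/2}\leq1+2x$, and hence
$\kappa_n\leq\frac{n+1}{n-1}$.

\begin{theorem}
\label{systole}
Let $\hM$ be a large covering of a closed Riemannian manifold $(M,g)$
of dimension $n\geq3$.  Then
\[
\omega_n\left(\tfrac12\sys(g,\hM)\right)^n\leq\kappa_n\vol(g).
\]
\end{theorem}

Since $\frac73<2\zeta(3)$, and $\kappa_n<2$ for $n\geq4$, the lower
bound in \eqref{mh} yields the following corollary.

\begin{corollary}
Every metric on an enlargeable manifold of dimension $n\geq3$
satisfies $\sys(g)^2\leq4\gamma_n\vol(g)^{2/n}$.
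\end{corollary}

Another consequence of Theorem~\ref{main} is that \eqref{geroch}
holds, with its sharp constant, in logarithmic mean over every
interval $(0,R)$.  We will use the following identity here and in
Section~\ref{six}.  If $K\geq0$ is a Borel function on $\hM\times\hM$
invariant under the diagonal action of $\Gamma$, if $m,m'$ are
measures on $M$, and if $F\subset\hM$ is a fundamental domain, then
\begin{equation}
\label{swap}
\int_{F}\int_{\hM}K(x,y)\,dm'(y)\,dm(x)
=\int_{F}\int_{\hM}K(x,y)\,dm(x)\,dm'(y).
\end{equation}
Indeed, both sides are integrals over $(\hM\times\hM)/\Gamma$.

\begin{corollary}
\label{mean}
Every metric on an enlargeable manifold satisfies
\[
\int_0^R\log\left(\frac{v(t)}{\omega_nt^n}\right)\frac{dt}t\geq0
\qquad\text{for all }R>0.
\]
\end{corollary}

\begin{proof}
Put $\varphi(t)=\log(v(t)/\omega_nt^n)$.  This function is continuous,
and is $O(t^2)$ near $0$.  Let $\nu$ be given by Theorem~\ref{main}
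for the universal cover, and let $w_x(t)=\int_{B(x,t)}\nu$.  Apply
\eqref{sob} to radial cutoffs of $B(x,t)$, followed by H\"older's
inequality.  For almost every $t$ we obtain
\[
w_x'(t)\geq n\left(\omega_n/v(t)\right)^{1/n}w_x(t)
\geq\frac{n-\varphi(t)}t\,w_x(t).
\]
Set $\Theta(R)=\int_0^R\varphi(t)\,dt/t$.  At a Lebesgue point $x$ of
$\nu$, integration gives
$w_x(R)\geq\nu(x)\,\omega_nR^ne^{-\Theta(R)}$.  On the other hand,
\eqref{swap} and Young's inequality
$\nu(x)^{p-1}\nu(y)\leq\frac1n\nu(x)^p+\frac1p\nu(y)^p$ give
\[
\int_M\nu(x)^{p-1}w_x(R)\leq v(R)\int_M\nu^p .
\]
Hence $\varphi\geq-\Theta$.  This means that $(R\,\Theta(R))'\geq0$,
so that $\Theta\geq0$.
\end{proof}

Positive scalar curvature would make $\varphi$ negative near $0$.
Thus Corollary~\ref{mean} recovers the fact that enlargeable manifolds
carry no such metric, see \cite{SY,GL,BZ}.  The proof uses neither
spinors nor the regularity of minimal hypersurfaces.

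\begin{remark}
We do not prove \eqref{geroch} at a prescribed radius, and we do not
know how to remove the factor $\kappa_n$.  Nor do we claim that the
weight in Theorem~\ref{main} is everywhere positive.  Essential
manifolds which are not enlargeable, such as real projective spaces,
are not covered.
\end{remark}

\section{A Brunn--Minkowski inequality on manifolds}
\label{four}

Let $X$ be a compact oriented Riemannian $n$-manifold with boundary.
Let $h:X\to\R^n$ be a smooth map with $|h|>1$ on $\partial X$, and of
nonzero degree about the origin.

\begin{proposition}
\label{bm}
Let $f_1,\dots,f_N$ be positive $C^1$ functions on $X$ with
$\sum_jf_j\leq1$.  Let $\mu_1,\dots,\mu_N$ be positive continuous
functions with $\int_X\mu_j<\omega_n$.  Then there are vectors
$T^1,\dots,T^N$ in the closed unit ball of $\R^n$, and a zero $y$ of
the map $\Phi=\sum_jf_jT^j-h$, such that
\[
\sum_jf_j(y)\,\mu_j(y)^{1/n}\leq|\Jac\Phi(y)|^{1/n}.
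\]
\end{proposition}

For constant $f_j$ and $h$ the identity, the analogous statement with
convex bodies in place of the ball is the classical Brunn--Minkowski
inequality.  We will choose the vectors $T^j$ one coordinate at a
time.  This follows H.~Knothe's proof of that inequality \cite{Kn},
which Gromov used to prove \eqref{iso} in $\R^n$ \cite{Gr4}.  Knothe's
parallel hyperplanes are replaced by level sets which are stable for a
thresholding rule like that of \cite{MBO}.  They play the part of the
stable hypersurfaces of \cite{SY,Gu1}.  Stability comes from the next
lemma, whose proof is an instance of M.~Struwe's monotonicity trick
\cite{St}.

\begin{lemma}
\label{stable}
Let $Q=\prod_{j=1}^N[-s_j,s_j]$, where $s_j>0$.  Let $D:Q\to\R^N$ be
continuous, and of class $C^1$ in the interior.  Assume that for each
$j$,
\begin{enumerate}
\item
$D_j(c)$ is nonincreasing in $c_i$ for every $i\neq j$;
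\item
$D_j\leq0$ on the face $c_j=-s_j$, and $D_j>0$ on the face $c_j=s_j$.
\end{enumerate}
Then there are an interior point $c$ and a vector $b$ such that all
the coordinates of $b$ and of $dD_c(b)$ are positive.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $D_j\geq\delta$ on the face $c_j=s_j$, for all
$j$.  For $0<t<\delta$, let $Q_t\subset Q$ be the set where
$D_j\geq t$ for all $j$.  It is compact and contains
$(s_1,\dots,s_N)$.  By (1), it is closed under taking coordinatewise
minima.  It therefore has a least element $c(t)$.

By (2) we have $c_j(t)>-s_j$.  If $D_j(c(t))>t$, then by (1) we could
lower the $j$-th coordinate slightly without leaving $Q_t$.  Hence
$D(c(t))=(t,\dots,t)$, and $c(t)$ is an interior point.  The
coordinates of $c(t)$ are nondecreasing in $t$, so they are all
differentiable at some $t$.  The vector $b=c'(t)$ has nonnegative
coordinates, and $dD_{c(t)}(b)=(1,\dots,1)$.  By (1), no coordinate of
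$b$ can vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bm}]
For $T\in\R^k$ with $|T|<1$, let
\[
S_k(T)=\omega_{n-k}\left(1-|T|^2\right)^{(n-k)/2}
\]
be the volume of the slice of the unit ball over $T$.  Thus
$S_0=\omega_n$ and $S_n=1$, and integrating $S_k$ in its last variable
gives $S_{k-1}$.  Let $\eta_\varepsilon\geq0$ be a smooth function of
integral $1$ supported in $[-\varepsilon,\varepsilon]$, and let
$H_\varepsilon(t)=\int_{-\infty}^t\eta_\varepsilon$.

\medskip\noindent{\em Step 1: slicing.}
Fix $\varepsilon>0$.  For $k=1,\dots,n$ we construct numbers $T^j_k$
and $b^j_k>0$, with $\sum_{l\leq k}(T^j_l)^2<1$, such that the
functions
\[
F_k=\sum_jf_jT^j_k-h_k,\qquad B_k=\sum_jf_jb^j_k,\qquad
W_k=\prod_{l\leq k}\eta_\varepsilon(F_l)B_l
\]
satisfy
\begin{equation}
\label{ind}
\int_X\mu_jW_k<S_k(T^j_1,\dots,T^j_k)\prod_{l\leq k}b^j_l
\qquad\text{for all }j.
\end{equation}
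For $k=0$, with $W_0=1$, this is the hypothesis on $\mu_j$.  Assume
\eqref{ind} for $k-1$.  Put $s_j=(1-\sum_{l<k}(T^j_l)^2)^{1/2}$ and
\begin{align*}
D_j(c)={}&\Big(\prod_{l<k}b^j_l\Big)
\int_{-s_j}^{c_j}S_k(T^j_1,\dots,T^j_{k-1},\tau)\,d\tau\\
&-\int_X\mu_jW_{k-1}\,H_\varepsilon\Big(\sum_if_ic_i-h_k\Big).
\end{align*}
Condition (1) of Lemma~\ref{stable} holds because $H_\varepsilon$ is
nondecreasing and $f_i>0$.  Condition (2) follows from
$0\leq H_\varepsilon\leq1$ and the induction hypothesis.  Take $c$ and
$b$ from the lemma, and set $T^j_k=c_j$ and $b^j_k=b_j$.  The
positivity of the $j$-th coordinate of $dD_c(b)$ is exactly
\eqref{ind}.

Write $\Phi_\varepsilon=(F_1,\dots,F_n)$ and
$w_\varepsilon=\prod_k\eta_\varepsilon(F_k)$.  For $k=n$ we have
obtained
\begin{equation}
\label{final}
\int_X\mu_j\,w_\varepsilon\prod_{k=1}^nB_k<\prod_{k=1}^nb^j_k
\qquad\text{for all }j.
\end{equation}

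\medskip\noindent{\em Step 2: a nondegenerate zero.}
We have $|\sum_jf_jT^j|\leq1$, whereas $\min_{\partial X}|h|>1$.
Hence for small $\varepsilon$, the map $\Phi_\varepsilon$ has nonzero
degree about each point of the cube $[-\varepsilon,\varepsilon]^n$,
and its image contains this cube.  By the area formula,
\[
\int_Xw_\varepsilon\,|\Jac\Phi_\varepsilon|\geq1 .
\]
Since $B_k\geq f_1b^1_k$, inequality \eqref{final} for $j=1$ gives
$\int_Xw_\varepsilon\leq C$, where $C=1/\min_X(\mu_1f_1^n)$ does not
depend on $\varepsilon$.  Therefore there is a point $y_\varepsilon$
with $w_\varepsilon(y_\varepsilon)>0$ and
$|\Jac\Phi_\varepsilon(y_\varepsilon)|\geq1/C$.

Let $\varepsilon\to0$ along a sequence for which $y_\varepsilon$ and
the vectors $T^j$ converge.  Then $\Phi_\varepsilon$ converges in
$C^1$ to a map $\Phi$ of the required form.  The limit $y$ of the
points $y_\varepsilon$ satisfies $\Phi(y)=0$ and $\Jac\Phi(y)\neq0$.
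In particular, $y\notin\partial X$.  The ratios $b^j_k/B_k(y)$ lie
between $0$ and $1/f_j(y)$.  We may assume that they converge to
numbers $\beta^j_k\geq0$, and then
\begin{equation}
\label{one}
\sum_jf_j(y)\,\beta^j_k=1\qquad\text{for all }k.
\end{equation}

\medskip\noindent{\em Step 3: localization.}
Given $0<\delta<1$, choose a small ball $U$ around $y$ on whose closure
$\Phi$ is a diffeomorphism, and on which
\[
\mu_j\geq(1-\delta)\mu_j(y),\quad f_j\geq(1-\delta)f_j(y),\quad
|\Jac\Phi|\leq(1+\delta)|\Jac\Phi(y)|.
\]
Then $B_k\geq(1-\delta)B_k(y)$ on $U$, for every $\varepsilon$.  For
small $\varepsilon$, the restriction of $\Phi_\varepsilon$ to $U$ has
degree $\pm1$ about each point of $[-\varepsilon,\varepsilon]^n$, so
that $\int_Uw_\varepsilon|\Jac\Phi_\varepsilon|\geq1$.  Thus
\[
\liminf_{\varepsilon\to0}\int_Uw_\varepsilon\geq
\frac1{(1+\delta)|\Jac\Phi(y)|}.
\]
Restrict the integral in \eqref{final} to $U$ and divide by
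$\prod_kB_k(y)$.  Letting first $\varepsilon$ and then $\delta$ tend to
$0$, we find
\[
\mu_j(y)\leq|\Jac\Phi(y)|\prod_k\beta^j_k\qquad\text{for all }j.
\]
The inequality of arithmetic and geometric means and \eqref{one} now
give
\[
\sum_jf_j(y)\mu_j(y)^{1/n}\leq
|\Jac\Phi(y)|^{1/n}\,\frac1n\sum_{k}\sum_jf_j(y)\beta^j_k
=|\Jac\Phi(y)|^{1/n}.\qedhere
\]
\end{proof}

The sum of the singular values of a matrix $A$ is a norm, and is at
least $n|\det A|^{1/n}$.  Apply this to
$d\Phi=\sum_jT^j\otimes df_j-dh$.  If $|dh|\leq L$ in the operator
norm, then the point $y$ of Proposition~\ref{bm} satisfies
\begin{equation}
\label{point}
\sum_j\left(nf_j\mu_j^{1/n}-|\nabla f_j|\right)(y)\leq nL .
\end{equation}

\section{Proof of Theorem~\ref{main}}
\label{five}

The idea is that \eqref{sob} is a family of conditions linear in
$\nu$, and that \eqref{point} rules out the dual obstruction.  A
similar duality underlies C.~Bavard's description of conformally
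extremal metrics \cite{Ba}.

A {\em test pair\/} $(f,\psi)$ consists of nonnegative compactly
supported functions on $\hM$, with $f$ of class $C^1$, $\psi$
continuous, and $\int\psi^n\leq1$.  It defines a continuous function
on $M$,
\[
u_{f,\psi}=\sum_{\gamma\in\Gamma}
\left(n\,\omega_n^{1/n}f\psi-|\nabla f|\right)\circ\gamma .
\]
The finite sums of such functions form a convex cone
$\mathcal C\subset C(M)$.

\begin{lemma}
\label{cone}
No function in $\mathcal C$ is everywhere positive.
\end{lemma}

\begin{proof}
Suppose that $\sum_iu_{f_i,\psi_i}\geq\delta>0$.  After scaling, we
may assume that $\sum_i\sum_\gamma f_i\circ\gamma\leq\frac12$.  Choose
$\varepsilon<\delta/4n$, and let $\phi:M'=\hM/\Gamma'\to S^n$ be as in
Definition~\ref{large}.  We arrange that $\phi$ equals the south pole
outside a compact set.  Let $c\in(0,\frac12)$ be a regular value of
the height $\phi_{n+1}$, and set
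\[
X=\{\phi_{n+1}\geq c\},\qquad h=2(\phi_1,\dots,\phi_n).
\]
Then $X$ is compact, $|h|>1$ on $\partial X$, and
$|dh|\leq2\varepsilon$.  The zeros of $h$ are the preimages of the
north pole, so the degree of $h$ is $\pm\deg\phi\neq0$.

For each pair $j=(i,\gamma\Gamma')$ consisting of an index and a
coset, define functions on $M'$ by
\[
\bar f_j=\sum_{\gamma'\in\Gamma'}f_i\circ(\gamma\gamma'),\qquad
\mu_j=\omega_n\sum_{\gamma'\in\Gamma'}\psi_i^n\circ(\gamma\gamma').
\]
We have $\sum_j\bar f_j\leq\frac12$ and $\int_{M'}\mu_j\leq\omega_n$.
Moreover,
\[
\bar f_j\,\mu_j^{1/n}\geq\omega_n^{1/n}
\sum_{\gamma'}(f_i\psi_i)\circ(\gamma\gamma'),\qquad
|\nabla\bar f_j|\leq\sum_{\gamma'}|\nabla f_i|\circ(\gamma\gamma').
\]
Hence $\sum_j(n\bar f_j\mu_j^{1/n}-|\nabla\bar f_j|)\geq\delta$ on
$M'$.  Only finitely many $\bar f_j$ have support meeting $X$, and we
discard the others.  Add a small positive constant to each
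$\bar f_j$.  Multiply each $\mu_j$ by a constant slightly less than
$1$, and add a still smaller positive constant.  The hypotheses of
Proposition~\ref{bm} are now satisfied, and the sum is still at least
$\delta/2$ on $X$.  Then \eqref{point} gives
$\delta/2\leq2n\varepsilon$, a contradiction.
\end{proof}

By Lemma~\ref{cone} and the Hahn--Banach theorem, $\mathcal C$ can be
separated from the open cone of positive functions.  We obtain a
nonzero finite positive measure $\nu$ on $M$ with $\int u\,d\nu\leq0$
for all $u\in\mathcal C$.  In other words,
\begin{equation}
\label{linear}
n\,\omega_n^{1/n}\int_{\hM}f\psi\,d\nu\leq\int_{\hM}|\nabla f|\,d\nu
\end{equation}
for every test pair.  For fixed $f$, the measure $f\nu$ therefore
defines a bounded functional on $L^n(\hM)$.  It follows that $\nu$ has
a density in $L^p(M)$, which we again denote by $\nu$.  Taking the
supremum over $\psi$ gives \eqref{sob} for nonnegative $C^1$
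functions.  The Lipschitz case follows by mollifying~$|f|$.

It remains to smooth the weight.  Choose vector fields
$Z_1,\dots,Z_q$ which span the tangent space of $M$ at every point.
For $a\in\R^q$, let $\phi_a$ be the time-one flow of $\sum a_iZ_i$.
It lifts to a diffeomorphism of $\hM$ commuting with $\Gamma$.  For
small $a$, both $\phi_a$ and its inverse are
$\theta^{-1/2}$-Lipschitz.  Hence
\[
\|\psi\circ\phi_a\|_{L^n}\leq\theta^{-1/2}\|\psi\|_{L^n},\qquad
|\nabla(f\circ\phi_a)|\leq\theta^{-1/2}|\nabla f|\circ\phi_a .
\]
Thus the measure $(\phi_a)_*\nu$ satisfies \eqref{linear} with the
left-hand side multiplied by $\theta$.  So does the average of these
measures against a smooth probability density supported near $a=0$.
The map $a\mapsto\phi_a(x)$ is a submersion near $a=0$ for every $x$,
so this average has a smooth density.  This proves
Theorem~\ref{main}.\qed

\section{Proof of Theorem~\ref{systole}}
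\label{six}

We estimate the radius of an embedded $g$-ball by the average length
of the gradient lines of a Green function with pole at its center.  We
then average over the center, using the volume of the isoperimetric
metric.  For surfaces, averages of this kind appear in \cite{KS2,CV},
with the geodesics of a metric of constant curvature in place of
gradient lines.  Here the symmetry of the Green function replaces the
invariance of the Liouville measure.

Let $V=\vol(g)$, and define $r$ by $\omega_nr^n=V$.  Fix $0<\theta<1$
and $\varepsilon>0$.  Let $\nu$ be a smooth weight given by
Theorem~\ref{main}, scaled so that the measure $dm=\nu^p\,d\!\vol$ has
total mass $m(M)=V$.  Approximating characteristic functions, we see
that bounded smooth domains of $\hM$ satisfy
\begin{equation}
\label{isom}
\int_{\partial\Omega}\nu\geq
\theta\,n\,\omega_n^{1/n}\,m(\Omega)^{(n-1)/n}.
\end{equation}
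In particular, $\hM$ is not compact.  Choose a smooth positive function
$\sigma$ on $M$ with
\begin{equation}
\label{sigma}
\theta^{-2}\nu^{\frac{n-2}{n-1}}\leq\sigma\leq
\theta^{-2}\nu^{\frac{n-2}{n-1}}+\varepsilon .
\end{equation}
For a bounded smooth domain $D\subset\hM$, let $G_D(x,y)$ be the
Dirichlet Green function of the operator $-\dive(\sigma\nabla\,\cdot\,)$.
It is symmetric in $x$ and $y$, and increases with $D$.  For
$G=G_D(x,\cdot)$ and every regular value $t>0$, the divergence theorem
gives
\begin{equation}
\label{flux}
\int_{\{G=t\}}\sigma|\nabla G|=1 .
\end{equation}
We compare $G$ with the Euclidean Green function
\[
E(s)=\frac{s^{2-n}}{n(n-2)\,\omega_n},
\]
by G.~Talenti's method \cite{Ta}.

\begin{lemma}
\label{talenti}
Let $k\geq0$ be a continuous nondecreasing function on $[0,\infty)$,
and let $G=G_D(x,\cdot)$.  If $m(D)\leq V$, then
\begin{equation}
\label{t1}
\int_Dk(G)\,dm\leq\int_0^rk\big(E(s)-E(r)\big)\,n\omega_ns^{n-1}\,ds .
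\end{equation}
For arbitrary $D$, every Borel set $Y\subset D$ with $m(Y)\leq V$
satisfies
\begin{equation}
\label{t2}
\int_Yk(G)\,dm\leq\int_0^rk\big(E(s)\big)\,n\omega_ns^{n-1}\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $A(t)=m(\{G>t\})$.  By \eqref{sigma} we have
$\nu^2/\sigma\leq\theta^2\nu^p$.  For almost every $t>0$, the
Cauchy--Schwarz inequality, \eqref{flux} and the coarea formula give
\[
\left(\int_{\{G=t\}}\nu\right)^2\leq
\int_{\{G=t\}}\frac{\nu^2}{\sigma|\nabla G|}\leq-\theta^2A'(t).
\]
Together with \eqref{isom}, this yields
$-A'\geq n^2\omega_n^{2/n}A^{2-2/n}$.  Write $A(t)=\omega_ns(t)^n$.
As long as $A(t)>0$, the function $E(s(t))$ is nondecreasing, and its
derivative is at least $1$ almost everywhere.  Hence $E(s(t))\geq t$.
If $m(D)\leq V$, we even have $E(s(t))\geq t+E(r)$.

Let $B_r\subset\R^n$ be the ball of radius $r$ about the origin.  If
$m(D)\leq V$, then $m(\{G>t\})$ is at most the volume of the set of
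$z\in B_r$ with $E(|z|)-E(r)>t$.  In general, $m(Y\cap\{G>t\})$ is at
most the volume of the set of $z\in B_r$ with $E(|z|)>t$.  Both
inequalities follow by integrating in $t$.
\end{proof}

We apply the lemma to the increasing function $k$ defined by
\[
k\big(E(s)-E(r)\big)=\frac1{n\omega_ns^{n-1}},\qquad0<s\leq r .
\]
The right-hand side of \eqref{t1} is then equal to $r$.  Since
$|E'(s)|=1/(n\omega_ns^{n-1})$, we also have
\begin{equation}
\label{k}
\int_0^\infty\frac{dt}{k(t)}=r .
\end{equation}
Finally, $E(s)=E(\tilde s)-E(r)$, where
$\tilde s^{\,2-n}=s^{2-n}+r^{2-n}$.  Hence the right-hand side of
\eqref{t2} equals $\int_0^r(s/\tilde s)^{n-1}ds=\kappa_nr$, by
\eqref{kappa}.

Fix $0<R<R'<\frac12\sys(g,\hM)$.  Every $g$-ball of radius $R'$ in
$\hM$ projects injectively to $M$, and so has $m$-measure at most $V$.
For each $x\in\hM$, choose a smooth domain $D_x$ with
\[
\overline B(x,R)\subset D_x,\qquad\overline{D_x}\subset B(x,R').
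\]
A domain chosen for $x$ also serves for nearby points.  By compactness
of $M$, we can therefore make the choice Borel and
$\Gamma$-equivariant, with finitely many domains modulo $\Gamma$.  Set
$K(x,y)=k(G_{D_x}(x,y))$ for $y\in D_x$, and $K(x,y)=0$ otherwise.
The function
\[
\rho(y)=\int_{\hM}K(x,y)\,dm(x)
\]
is $\Gamma$-invariant, and we view it as a function on $M$.

\begin{lemma}
\label{rho}
We have $\int_M\rho\,dm\leq rV$ and $\rho\leq\kappa_nr$.
\end{lemma}

\begin{proof}
By \eqref{t1}, $\int K(x,y)\,dm(y)\leq r$ for every $x$.  The first
claim follows from \eqref{swap}.

Now fix $y$, and let $D$ be a bounded smooth domain containing
$B(y,2R')$.  If $y\in D_x$, then $x\in B(y,R')$ and $D_x\subset D$.
Therefore
\[
G_{D_x}(x,y)\leq G_D(x,y)=G_D(y,x).
\]
The second claim follows from \eqref{t2}, applied to $G_D(y,\cdot)$
and $Y=B(y,R')$.
\end{proof}

Let $x\in\hM$ and $G=G_{D_x}(x,\cdot)$.  The function
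$\chi=\max(R-d_g(x,\cdot),0)$ is $1$-Lipschitz and has compact support
in $D_x$.  Hence
\[
R=\chi(x)=\int_{D_x}\sigma\langle\nabla G,\nabla\chi\rangle
\leq\int_{D_x}\sigma|\nabla G| .
\]
By the coarea formula, \eqref{flux} and \eqref{k}, the integral of
$\sigma|\nabla G|^2/k(G)$ over $D_x$ equals $r$.  The Cauchy--Schwarz
inequality now gives
\[
R^2\leq r\int_{\hM}K(x,y)\,\sigma(y)\,d\!\vol(y).
\]
Integrate over $x$ in a fundamental domain with respect to $m$.  By
\eqref{swap}, \eqref{sigma} and Lemma~\ref{rho},
\begin{equation}
\label{avg}
R^2V\leq r\int_M\rho\,\sigma\leq
\theta^{-2}r\int_M\rho\,\nu^{\frac{n-2}{n-1}}
+\varepsilon\kappa_nr^2V .
\end{equation}
H\"older's inequality and Lemma~\ref{rho} yield
\begin{align*}
\int_M\rho\,\nu^{\frac{n-2}{n-1}}
&\leq\left(\int_M\rho^{\frac n{n-2}}\,dm\right)^{\frac{n-2}n}V^{\frac2n}\\
&\leq\left((\kappa_nr)^{\frac2{n-2}}\,rV\right)^{\frac{n-2}n}V^{\frac2n}
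=\kappa_n^{2/n}\,rV .
\end{align*}
Substituting in \eqref{avg}, we obtain
$R^2\leq(\theta^{-2}\kappa_n^{2/n}+\varepsilon\kappa_n)\,r^2$.  Let
$\varepsilon\to0$ and $\theta\to1$, and let $R$ tend to
$\frac12\sys(g,\hM)$.  We conclude that
\[
\omega_n\left(\tfrac12\sys(g,\hM)\right)^n\leq
\kappa_n\,\omega_nr^n=\kappa_n\vol(g),
\]
which proves Theorem~\ref{systole}.\qed

\end{document}
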